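# On moves between branched coverings of $S^n$: the case of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we prove that finitely many local moves, together with the addition of trivial sheets, relate any two presentations of a closed oriented PL $n$-manifold as a branched covering of $S^n$ of bounded local complexity. Every manifold has such presentations, and they include all simple coverings branched over locally flat submanifolds. We give two versions. In the first, one set of moves serves all degrees. In the second, the degree stays bounded throughout.

**Contents.** 0. Introduction. 1. Preliminaries. 2. Bounded triangulations. 3. Moves I: any number of sheets. 4. Moves II: a bounded number of sheets. 5. Some open questions. Appendix A. Smoothings.

## 0. Introduction

By a theorem of Alexander [A], every closed oriented PL $n$-manifold is a branched covering of $S^n$. Such a covering is recorded by its branch set, labelled by permutations of the sheets, and one wants to know when two labelled sets present the same manifold.

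For $n=3$, where three sheets and a link are enough ([H], [M]), this is well understood. Two local moves suffice for simple coverings of degree 3 once a fourth trivial sheet is added (Piergallini [P1], [P2]), and for degree 4 once a fifth is added (Apostolakis [Ap]). Bobtcheva and Piergallini [BP] showed that they suffice after stabilization to any common degree $\ge4$; see also [Mk]. For $n=4$, every manifold is a simple 5-sheeted covering branched over a surface [IP], and [BP] gives moves for coverings of the 4-ball that correspond to slides and cancellations in 2-handlebodies. We know of no published set of moves for closed manifolds of dimension four or more. So the problem posed in [Ap] leads to the following one:

> *For a given $n$, is there a finite set of local moves relating any two presentations of the same $n$-manifold as a branched covering of $S^n$?*

Some restriction on the presentations is necessary, since finitely many moves can remove only finitely many kinds of singular points from a branch set. Singular points cannot simply be forbidden in high dimensions [BE]. We therefore bound the *complexity* of a covering, a local quantity (Definition 1.1.2), and give two affirmative answers for every $n\ge4$:

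**Theorem 3.3.1** gives, for each bound on the complexity, a finite set of local moves which, together with stabilization, relates any two presentations of the same manifold, whatever their degrees. In particular one finite set of moves serves all simple coverings branched over locally flat submanifolds.

**Theorem 4.2.1** shows that if the two degrees are also bounded, then a bounded number of trivial sheets is enough. By Theorem 4.2.2 this finite calculus applies to every closed connected oriented PL $n$-manifold.

The moves are shown to exist but are not listed, and we do not compute the bounds. The intermediate coverings may be non-simple and have singular branch sets even when the given ones do not.

Pachner's theorem [Pa] does not settle the question, because it gives no control over vertex links. We prove instead that PL manifolds have triangulations of bounded valence, and that any two such are concordant with bounded valence (Theorem 2.3.1). Existence is known for 3-manifolds [CT], and for smooth manifolds by Whitney's grid method [Wh]. Our PL argument depends on the finiteness of the groups of homotopy spheres.

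Three other ideas are borrowed. Replacing an orientation-reversing ball by its complement is Alexander's device. Lemma 1.2.1 extends the "circumcision" move of [Ap]. The use of a generic function to separate the components of one-dimensional fibers follows, as we recall it, Gromov's construction of maps of bounded multiplicity [G].

Section 1 defines the moves and explains how to add a sheet along a graph. Section 2 treats triangulations. Sections 3 and 4 prove the two answers, and Section 5 lists some questions. The Appendix states what we need from smoothing theory.

## 1. Preliminaries

We work in the PL category [RS]. Manifolds are compact unless they are open sets or products with $\mathbb R$. Outside Section 2, $n\ge4$, manifolds are oriented, and homeomorphisms between total spaces preserve orientation. We write $S^n=\mathbb R^n\cup\{\infty\}$.

### 1.1. Generalities

**Definition 1.1.1.** A map between $n$-manifolds is *nondegenerate* if it embeds every simplex of some triangulation. A *(branched) covering* is a nondegenerate map $f:X\to Y$ with $f^{-1}(\partial Y)=\partial X$ that preserves orientation on every $n$-simplex. A *presentation* of a closed connected manifold $M$ is a covering $M\to S^n$. Two coverings of $S^n$ are *isotopic* if they differ by orientation-preserving homeomorphisms of the total space and of $S^n$.

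Over a small ball around a point $y$, a covering is a disjoint union of cones. Those of degree one are *trivial sheets*. The sum of the degrees of the others is the number of *ramified sheets* at $y$. The points where this number is positive form the *branch set*.

**Definition 1.1.2.** The *valence* of a triangulation is the largest number of simplices containing one vertex. A covering of $S^n$ has *complexity at most $C$* if it has at most $C$ ramified sheets at each point and its branch set is a subcomplex of a triangulation of $S^n$ of valence at most $C$.

Apart from trivial sheets, such coverings have only finitely many local models.

**Definition 1.1.3.** A *local move* is a pair $(u,u')$ of coverings of an $n$-ball $D$, with the same restriction over $\partial D$, whose total spaces are homeomorphic relative to the boundary. It is applied in a ball of $S^n$ over which a covering consists of $u$ and some trivial sheets, by replacing $u$ with $u'$, or conversely.

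The move has *size at most $C$* if its degree is at most $C$ and the sphere $D\cup_\partial D$ has a triangulation with at most $C$ simplices in which the equator and the two branch sets are subcomplexes.

A local move does not change the total space. Up to homeomorphism there are finitely many moves of size at most $C$.

**Convention.** *Bounded* means bounded in terms of $n$ and the constants in the hypotheses, independently of the manifold. Each construction below turns bounded data into bounded data, and only boundedly many are applied in succession.

### 1.2. Adding a sheet along a graph

Let $f:X\to S^n$ be a covering, with $X$ possibly disconnected. A finite graph $G\subset X$ is *admissible* if $f$ embeds it in the complement of the branch set. A *strip* along $G$ is a thin regular neighborhood $T$ of $G$ in a locally flat hypersurface, which may be one-sided.

Cut $X$ along $T$, cut a new copy of $S^n$ along $f(T)$, and glue crosswise. This gives a covering $f_T$ with one more sheet, additionally branched over $f(\partial T)$. Growing or retracting a free edge of $G$ changes $f_T$ only by an isotopy.

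When $G$ is a point, this is the addition of a trivial sheet, or *stabilization*. If $X$ is connected, the small sphere $f(\partial T)$ can be dragged to any sheet. So the stabilization of a presentation to a given degree is unique up to isotopy.

Let $N$ be a regular neighborhood of $G$, and let $e:N\to S^n$ be the reflection in $T$ followed by $f$. The total space of $f_T$ is
$$E(X,N,e)=\overline{X\setminus N}\ \cup_e\ \overline{S^n\setminus e(N)}.$$
This formula makes sense for any orientation-reversing embedding $e$. We also use it with a ball $D$ in place of $S^n$. In that case $G$ may have endpoints on $\partial X$, and the gluing is along the frontier of $N$.

**Lemma 1.2.1.** *Suppose that an $(n-1)$-sphere $\Sigma\subset\operatorname{int}X$ meets $G$ transversally in one point. Let $X'$ be obtained by cutting $X$ along $\Sigma$ and capping with two balls, and let $N'$ be $N$ with a short slice around $\Sigma$ removed. Then $E(X,N,e)$ and $E(X',N',e|N')$ are homeomorphic relative to the boundary.*

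*Proof.* Let a collar $\Sigma\times[-1,1]$ meet $N$ in the slice $\delta\times[-1,1]$, and let $\delta'$ be the disc of $\Sigma$ complementary to $\delta$. The first manifold contains the ball $\delta'\times[-1,1]$. The second is obtained by replacing this ball with the union of the two caps and $e(\delta\times[-1,1])$, joined along $\delta\times\{\pm1\}$. That union is a ball with the same boundary. ∎

**Lemma 1.2.2.** *Suppose that $f$ has at most $C$ ramified sheets at each point. Let $G,G'$ be admissible graphs that are ambient isotopic in $X$, and let $T$ be a strip along $G$. Then, for some strip $T'$ along $G'$, the coverings $f_T$ and $f_{T'}$ are related by isotopy and local moves of bounded size.*

*Proof.* Put the isotopy $G_s$ in general position. Since $n\ge4$, $f$ is injective on every $G_s$. The image meets the branch set only at finitely many times, when an interior point of an edge passes transversally through the interior of an $(n-2)$-simplex. Between these times the motion of $f(G_s)$ extends to an isotopy of $S^n$ that fixes the branch set and carries the strip along.

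At a crossing, take a small ball $D$ around the crossing point. Over $D$ the covering is a union of maps $z\mapsto z^k$ times the identity of an $(n-2)$-ball. In one component $V$ of the preimage, an arc $\gamma$ of the graph is replaced by an arc $\gamma'$ with the same ends, passing on the other side of $z=0$. Any twisting of the strip can be pushed out of $D$. So, apart from uninvolved trivial sheets, there are finitely many such pictures.

For each picture choose a strip along $\gamma'$ that agrees with the old one at the ends. The arcs $\gamma,\gamma'$ are isotopic in $V$ relative to their ends, and so are their images in $D$. Hence the two total spaces over $D$ are glued from the same two pieces, by maps that differ by a change of framing of an arc. This change is an element of $\pi_1SO(n-1)=\mathbb Z/2$.

If the element is trivial, the total spaces are homeomorphic relative to the boundary. Otherwise give the new strip a half twist. Its normal line turns through $\pi$, so the reflection in the gluing map changes by a full rotation, which is the generator. In either case we have a local move. ∎

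## 2. Bounded triangulations

### 2.1. Grids

A *cell complex* is a finite partition of a polyhedron into open convex cells, the boundary of each being a union of cells. It is *bounded* if each closed cell meets boundedly many others. For triangulations this means bounded valence, and the barycentric subdivision of a bounded complex is bounded.

The *standard subdivision of order $k$* of a triangulation is its barycentric subdivision followed by the edgewise subdivision of every simplex, with each edge cut into $k$ parts. Its valence is bounded independently of $k$, its simplices have finitely many shapes, and its mesh tends to zero.

**Lemma 2.1.1.** *Consider finitely many convex polytopes in $\mathbb R^m$, $m\le n+1$, each with boundedly many faces, such that each point lies in boundedly many of them. Then a cube containing them has an arbitrarily fine bounded triangulation in which they are subcomplexes.*

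*Proof.* Take a cubical grid so fine that the star of each grid cell meets boundedly many of the polytopes. Cut each open grid cell by the hyperplanes defining the polytopes that meet its star. A face of a cell is cut at least as finely as the cell itself, so this gives a bounded cell complex. Subdivide it barycentrically. ∎

**Definition 2.1.2.** Two triangulations of a closed manifold $M$ are *boundedly concordant* if $M\times[0,1]$ has a bounded triangulation, with the projection to $[0,1]$ linear on simplices, whose ends are isomorphic to the given triangulations. If $M$ is oriented, these isomorphisms must preserve its orientation.

**Lemma 2.1.3.** *A bounded triangulation $K$ of a closed $n$-manifold is boundedly concordant to each of its bounded subdivisions $L$.*

*Proof.* Choose a map $\varphi$ into the open positive orthant of $\mathbb R^n$ that is linear and injective on each simplex of $K$. Let $K_j$ have the cells $\sigma\cap\varphi^{-1}(q)$, where $\sigma\in K$ and $q$ is a cell of the grid of mesh $2^{-j}$. Define $L_j$ likewise.

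These complexes are bounded uniformly in $j$, because two such cells can meet only if their simplices meet and their grid cells meet. For very negative $j$ they are $K$ and $L$. Passing from $j$ to $j+1$ cuts each cell into boundedly many. For large $j$, each cell of $K_j$ lies in the open star of a vertex of $L$, so $L_j$ cuts it into boundedly many cells.

Thus $K$ and $L$ are joined by a sequence of uniformly bounded complexes in which, of any two consecutive terms, one cuts each cell of the other into boundedly many. For each such pair take the prisms over the coarser complex, with one end subdivided by the finer. Stack these layers. Finally cone off, in order of increasing dimension, every cell not contained in the two ends. ∎

**Remark 2.1.4.** If $K$ is the boundary of a simplex, we may use radial frusta instead of prisms. We get a bounded linear triangulation of the shell between two concentric simplices, with $L$ on the inner boundary and the outer boundary not subdivided.

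### 2.2. Linear charts

**Lemma 2.2.1.** *Let $K_0,K_1$ be triangulations of valence at most $C$ of a closed $n$-manifold. Let $B$ be an $n$-dimensional submanifold that is a subcomplex of both and lies in an open set $U$ homeomorphic to an open subset of $\mathbb R^n$. Suppose that $K_0$ and $K_1$ coincide outside $B$ and have the same simplices meeting $\partial B$.*

*Then there are bounded subdivisions $K_i'$, coinciding outside $\operatorname{int}B$, and embeddings $\psi_i:B\to\mathbb R^n$, linear on the simplices of $K_i'$, which agree on $\partial B$ and have the same image.*

*Proof.* After a barycentric subdivision, both complexes fold simplicially onto an $n$-simplex $\Delta^n$. Give $U$ the smoothing $\alpha$ coming from $\mathbb R^n$. We first change $\alpha$ so that it has finitely many local models. The *model* at a simplex $\sigma$ is the isomorphism class of the following triple: the union of the simplices meeting $\sigma$, the simplex $\sigma$, and the germ of $\alpha$ along $\sigma$.

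Suppose that the models at the proper faces of $\sigma$ belong to a fixed finite list. Since the valence is bounded, there are finitely many possibilities for the neighborhood of $\sigma$ together with the germ of $\alpha$ along $\partial\sigma$. For each possibility, the extensions of this germ along $\sigma$ fall into finitely many concordance classes relative to $\partial\sigma$, by (A3). Fix a representative of each class once and for all. By (A2), a concordance of $\alpha$, constant near the simplices already treated, makes it one of these representatives at every simplex of the given dimension.

Treat the simplices of $\partial B$ in this way, in order of increasing dimension, and call the result $\alpha$ again. Then treat the other simplices of $B$, separately for $K_0$ and $K_1$. We obtain smoothings $\alpha_0,\alpha_1$, concordant to $\alpha$ relative to $\partial B$, whose models belong to a finite list depending only on $n$ and $C$.

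Each model is smooth on some subdivision of its simplex. So there is a single subdivision of $\Delta^n$, depending only on $n$ and $C$, whose pullback to $K_i$ is smooth for $\alpha_i$ on $B$. This pullback is bounded.

By (A1), $(U,\alpha_i)$ is diffeomorphic to $(U,\alpha)$ by a map fixed near $\partial B$, and $(U,\alpha)$ is diffeomorphic to an open subset of $\mathbb R^n$. We thus have two embeddings $B\to\mathbb R^n$, smooth and of maximal rank on simplices, that agree on $\partial B$. Pass to standard subdivisions $K_i'$ of the same high order, and let $\psi_i$ be the secant maps. By (A4) they are embeddings. They agree on $\partial B$, and therefore have the same image. ∎

**Corollary 2.2.2.** *Suppose that two bounded triangulations of a closed $n$-manifold have a common subcomplex whose complement has its closure in an open set homeomorphic to an open subset of $\mathbb R^n$. Then they are boundedly concordant.*

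*Proof.* After a fine standard subdivision, a suitable derived neighborhood of that closure is a submanifold $B$ as in Lemma 2.2.1. Identify the two copies of $B$ by $\psi_0$ and $\psi_1$. Extend their common boundary values to a map $\varphi$ from the rest of the manifold to $\mathbb R^n$, linear on simplices.

Take a grid so fine that each cube meets boundedly many simplices of $\psi_0(B)$ and of $\psi_1(B)$. The cells $\sigma_0\cap\sigma_1\cap q$ inside $B$, with $\sigma_i\in K_i'$, and the cells $\sigma\cap\varphi^{-1}(q)$ outside form a bounded common subdivision. Apply Lemma 2.1.3. ∎

### 2.3. Existence and uniqueness

**Theorem 2.3.1.**

*(a) Every compact $n$-manifold $W$ has a bounded triangulation. If a bounded triangulation of $\partial W$ is given, its barycentric subdivision extends to a bounded triangulation of $W$.*

*(b) Any two bounded triangulations of a closed $n$-manifold are boundedly concordant.*

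*Proof.* (a) A bounded triangulation of a sphere $S^{j-1}$ can be identified with $\partial\Delta^j$ by a homeomorphism that is linear on one top simplex. By Corollary 2.2.2 the two are boundedly concordant. Coning off $\partial\Delta^j$, we see that the given triangulation extends to a bounded triangulation of the ball.

Now extend the triangulation of $\partial W$ to any triangulation of $W$. Consider the dual cells in $W$ together with the dual cells in $\partial W$. They are balls, and each point lies in boundedly many of them. Those in $\partial W$ are already triangulated by the barycentric subdivision. Triangulate the others in order of increasing dimension, using the previous paragraph. The valence is bounded after each of these $n+1$ rounds.

(b) Call the triangulations $K,L$ and the manifold $M$. Cover $M$ by open sets $U_0,\dots,U_n$, each a finite disjoint union of open balls. Choose compact sets $Z_j$ covering $M$ and open sets $U_j'$ with $Z_j\subset U_j'$ and $\overline{U_j'}\subset U_j$.

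We construct triangulations $K_j$, boundedly concordant to $K$, such that $K_j$ coincides near $Z_0\cup\dots\cup Z_j$ with a bounded subdivision $L_j$ of $L$. Start with $K_{-1}=K$ and $L_{-1}=L$.

Pass to standard subdivisions of $K_{j-1}$ and $L_{j-1}$ of the same high order. Use the first near $M\setminus U_j'$ and the second near $Z_0\cup\dots\cup Z_j$. These two closed sets meet only inside $Z_0\cup\dots\cup Z_{j-1}$, near which the subdivisions coincide. So we have triangulated a neighborhood of their union. Restrict to a derived neighborhood and extend over its complement by (a).

The result $K_j$ coincides with a bounded subdivision of $K_{j-1}$ outside $U_j'$. By Corollary 2.2.2 and Lemma 2.1.3 it is boundedly concordant to $K_{j-1}$. Finally $K_n=L_n$, which is boundedly concordant to $L$. ∎

**Proposition 2.3.2.** *A covering of $S^n$ branched over a locally flat submanifold, with boundedly many ramified sheets at each point, has bounded complexity.*

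*Proof.* Give the branch set a bounded triangulation. A locally flat submanifold of codimension two has a normal disc bundle [W]. This bundle is pulled back from a fixed PL disc bundle over a finite complex, the $n$-skeleton of $BO(2)$. Triangulate the fixed bundle so that its projection is simplicial and its zero section is a subcomplex.

The classifying map has a simplicial approximation on a fine standard subdivision of the branch set. The pullback is then a bounded cell complex, whose cells are fiber products of simplices. Triangulate it, and extend over the rest of $S^n$ by Theorem 2.3.1(a). ∎

## 3. Moves I: any number of sheets

### 3.1. Folded maps

Let $M$ be closed and connected, and let $F:M\to\mathbb R^n$ be nondegenerate. Suppose that its orientation-reversing part is a union of balls $N_a$ with disjoint interiors, each embedded by $F$. Suppose also that the balls are colored with $r$ colors, so that balls of the same color have disjoint images.

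Take one copy of $S^n$ for each color. For each $a$, remove the interior of $N_a$ from $M$, remove the interior of $F(N_a)$ from the sphere of its color, and identify the boundaries by $F$. We get a closed oriented manifold $X$. The map $F$ and the identity maps of the spheres define the *associated covering* $X\to S^n$. It has degree $r$, as one sees over $\infty$.

Let $\Sigma_a\subset X$ be the boundary of a small regular neighborhood of $F(N_a)$ in the sphere of its color. The spheres $\Sigma_a$ are disjoint. Cutting along them and capping gives back $M$ and the $r$ spheres.

Call a graph in $X$ *good* if, up to isotopy, it crosses each $\Sigma_a$ exactly once and meets each of these $r+1$ pieces in a tree. By Lemma 1.2.1, adding a sheet along a good admissible graph yields a connected sum of $M$ with spheres, that is, a presentation of $M$.

**Lemma 3.1.1.** *A presentation $f$ of bounded complexity and of any degree $d$ is isotopic to the covering associated with a map $F:M\to\mathbb R^n$ having these properties:*

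1. *$F$ is linear on a bounded triangulation;*
2. *$F$ reverses orientation on exactly $d$ disjoint simplices, each with its own color;*
3. *the vertices of these $d$ simplices have independent generic images, and the other vertices have generic images, except that those with the same image under $f$ keep the same image.*

We call $F$ a *folded form* of $f$.

*Proof.* After two barycentric subdivisions, some $n$-simplex of $S^n$ misses the branch set. Apply Lemma 2.2.1, with $K_0=K_1$, to the complementary ball, and extend the embedding to a homeomorphism of $S^n$. We may take it to preserve orientation.

By Lemma 2.1.1 and Remark 2.1.4, the branch set is now a full subcomplex of a bounded triangulation of a simplex $\Delta\subset\mathbb R^n$. The boundary of $\Delta$ is not subdivided, and the simplices meeting it miss the branch set. Move the vertices into generic position, and lift the triangulation to $f^{-1}(\Delta)$. The lift is bounded because the number of ramified sheets is.

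The rest of $M$ consists of $d$ balls. Regard each as one simplex, and let $F$ map it onto $\Delta$. Put $F=f$ on $f^{-1}(\Delta)$. The associated covering is $f$. Finally move the images of the vertices of these $d$ simplices slightly and independently. This changes neither the branch set nor the monodromy of the associated covering. ∎

### 3.2. Sweeping

Let $F_0,F_1$ be folded forms of presentations $f_0,f_1$ of $M$.

**Definition 3.2.1.** A *folded path* is a nondegenerate map $F=(F',\tau):M\times\mathbb R\to\mathbb R^n\times\mathbb R$, linear on finitely many convex pieces, with the following structure.

- The height $\tau$ increases along each line $\{x\}\times\mathbb R$. Moreover $F'(x,t)=F_0(x)$ for $t\ll0$, and $F'(x,t)=F_1(x)$ for $t\gg0$.
- The orientation-reversing part is divided into finitely many *cells* with disjoint interiors, each mapped homeomorphically onto a convex polyhedron. Near the two ends, the cells are the reversed simplices of $F_0$ or $F_1$ times a half-line.
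- The cells are colored so that cells of the same color have disjoint images.

A point of $M\times\mathbb R$ is *regular* if it lies on no face of codimension at least two of a cell, and $F$ is locally a homeomorphism there or a simple fold along a facet of a cell. Otherwise it is *singular*.

The path is *bounded* if each fiber of $F$ contains boundedly many singular points, and near each singular point $F$ is linear on boundedly many simplices, with the cells as subcomplexes.

**Proposition 3.2.2.** *If there is a bounded folded path with $r$ colors, then the stabilizations of $f_0$ and $f_1$ to degree $r+1$ are related by isotopy and local moves of bounded size. The bound does not depend on $r$.*

*Proof.* Triangulate so that $F$ is simplicial and the cells are subcomplexes, away from the product ends. Add to $\tau$ a small generic linear function of $F'$. Then no two vertices of the target have the same height. Since $\tau$ still increases along the lines, every level $M_s=\tau^{-1}(s)$ is a copy of $M$.

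If $s$ is not the height of a vertex, the cells cut $M_s$ in balls. So §3.1 gives an associated covering $g_s:X_s\to S^n$ of degree $r$, with boundedly many ramified sheets at each point. We will carry a good admissible graph $G\subset X_s$ and a strip $T$ from $s\ll0$ to $s\gg0$, changing $(g_s)_T$ only by isotopy and moves of bounded size.

This will suffice. For $s\ll0$, the covering $g_s$ is $f_0$ together with some separate copies of $S^n$. A good graph is then a tree in each component, and retracting the trees to points shows that $(g_s)_T$ is the stabilization of $f_0$. The same holds at the other end.

Between the heights of vertices, $g_s$ changes by an isotopy, which carries $T$ along. It remains to pass one vertex $y$, at height $s$.

*Step 1. The local change.* Choose a small cube $D\subset\mathbb R^n$ centered at the projection of $y$, and then a much smaller $\delta>0$. Outside $D$, the coverings $g_{s-\delta}$ and $g_{s+\delta}$ differ by an isotopy. Over $D$ they are two coverings $u_-,u_+$ with the same boundary.

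Regular points of $F^{-1}(y)$ contribute only trivial sheets. Since the path is bounded, there are therefore finitely many possible pairs $(u_-,u_+)$, apart from sheets that are trivial in both.

The part of $M_{s\pm\delta}$ over $D$ is a union of balls, one for each point of $F^{-1}(y)$. At most one cell of each color has $y$ in its image, and there are three kinds of such cells.

- The cell is present on both sides of $s$. It then either contains one of the balls or meets it in a ball with a face on the boundary. Replacing that part by its complement in $D$ does not change the topology. We can choose its sphere $\Sigma_a$ to miss the part over $D$.
- The cell *dies*, meaning that $y$ is its highest point. It meets $M_{s-\delta}$ in a small ball in the interior. Replacing this by its complement in $D$ creates a hole, whose boundary is parallel to $\Sigma_a$.
- The cell *is born*, meaning that $y$ is its lowest point. It creates such a hole in $u_+$.

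Thus the components of the total spaces of $u_\pm$ are balls with holes. Cutting along the spheres of the holes and capping turns both total spaces into the same disjoint union $V$ of balls, relative to the boundary.

*Step 2. The move.* For each of the finitely many possibilities, make the following choices once. For each dying cell, choose an admissible arc in $u_-$ from the outer boundary of its component to its hole, and choose two short free arcs in $u_+$ starting from the same boundary points. For each cell that is born, do the same with $u_-$ and $u_+$ exchanged. Take the images of the arcs disjoint on each side, and choose strips along them that agree on the boundary.

Adding a sheet along these strips gives two coverings of $D$ with the same boundary. By Lemma 1.2.1, each total space is homeomorphic, relative to the boundary, to $V\sqcup D$ glued along the same collection of boundary discs. So this pair is a local move. It comes from a finite list.

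*Step 3. Positioning the graph.* By Lemma 1.2.2 we may move $G$ by any ambient isotopy of $X_{s-\delta}$. We may also grow free edges.

First push $G$ off the components over $D$ that are balls. A component with holes is a regular neighborhood of its spheres $\Sigma_a$ joined by a tree, and we can choose that tree disjoint from $G$. Since $G$ crosses each $\Sigma_a$ once, we can arrange that it meets the component in one arc for each hole. The component is simply connected and $n\ge4$, so these arcs can be moved to the chosen ones.

For each cell about to be born, grow the two chosen free arcs. One grows from the tree in the piece coming from $M$, and the other from the tree in the sphere of the cell's color. Finally push any twisting of the strips out of $D$.

Now apply the move of Step 2. It cuts the graph at each sphere that disappears, and it joins two trees across each new sphere. The new graph is therefore good. ∎

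### 3.3. The first answer

**Theorem 3.3.1.** *For every $n\ge4$ and every $C$ there is a finite set of local moves with the following property. Two presentations of complexity at most $C$, of arbitrary degrees, have homeomorphic total spaces if and only if, after stabilization, they are related by isotopy and these moves.*

*Proof.* Isotopy, stabilization and local moves preserve the total space. For the converse, let $F_0,F_1$ be folded forms of two presentations of $M$. We construct a bounded folded path.

By Theorem 2.3.1(b), a bounded triangulation of $M\times[0,1]$ joins the triangulations of $F_0$ and $F_1$. Attach layers of prisms $M\times[-1,0]$ and $M\times[1,2]$. Triangulate them by coning off the prisms in order of increasing dimension, leaving their ends undivided.

Put $\tau=t$. Let $F'=F_0$ for $t\le-1$ and $F'=F_1$ for $t\ge2$. At the remaining vertices choose $F'$ generically, but close to $F_0$ or $F_1$ in the two layers. Extend linearly.

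For each reversed simplex $\Delta_i$ of $F_0$, take as a cell the union of $\Delta_i\times(-\infty,-1]$ and the simplex with base $\Delta_i\times\{-1\}$. Its image is convex. Do the same at the other end. Let every other reversed simplex be a cell, and give each cell its own color.

A small perturbation of vertices preserves orientations and local degrees. So each singular point lies in a simplex, or a half-infinite prism, of dimension less than $n$ and of one of two kinds.

The first kind lies in the ramification set of $f_0$ times $(-\infty,0]$, or in that of $f_1$ times $[1,\infty)$. Boundedly many of these pass over any point. This holds for the product maps by the bound on the complexity, and it persists under a small perturbation.

For the second kind, all vertices have independent generic images under $F'$. If very many of these passed over one point, bounded valence would let us select $n+2$ with no vertices in common. Their images have dimension at most $n-1$ and can be translated independently in the $\mathbb R^n$ direction. Generically, $n+2$ such sets in $\mathbb R^{n+1}$ have no common point.

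So the path is bounded, and Proposition 3.2.2 applies. The required finite set consists of all local moves of the resulting bounded size. ∎

By Proposition 2.3.2 we obtain the analogue, in every dimension, of the stable equivalence asked for in Question 3 of [Ap].

**Corollary 3.3.2.** *For every $n\ge4$, one finite set of local moves, together with isotopy and stabilization, relates any two simple coverings of $S^n$ that are branched over locally flat submanifolds and present the same manifold.* ∎

## 4. Moves II: a bounded number of sheets

In Proposition 3.2.2 the degree is governed by the number of colors. To bound it, we need a folded path whose fibers have bounded cardinality.

### 4.1. Maps of bounded multiplicity

**Proposition 4.1.1.** *Let $F_0,F_1$ be folded forms of presentations of $M$ with degree and complexity at most $C$. There is a nondegenerate map*
$$F=(F',\tau):M\times[-1,2]\to\mathbb R^n\times\mathbb R,$$
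*linear on a bounded triangulation, such that $\tau$ increases along the lines, $F'$ equals $F_0$ and $F_1$ near the ends, and every point has boundedly many preimages.*

*Similarly, every closed oriented $n$-manifold has a nondegenerate map to $\mathbb R^n$, linear on a bounded triangulation, with boundedly many preimages of every point.*

*Proof. Step 1. A projection.* Let $W=M\times[-1,2]$ consist of a bounded concordance and two collars, the collars being triangulated without new vertices. Write $F_i=(p_i,h_i)$ with $p_i:M\to\mathbb R^{n-1}$.

Define $p=(p',\tau):W\to\mathbb R^n$, linear on simplices, as follows. The function $\tau$ is a small generic perturbation of $t$. The map $p'$ equals $p_i$ on the collars and is generic at the other vertices. Then $p$ is injective on every simplex of dimension at most $n$.

Each point lies in the images of boundedly many simplices of dimension less than $n$. Otherwise, since the valence and the degrees are bounded, we could select $n+1$ of them whose images can be translated independently. Generically these have no common point.

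Call the points of the $(n-1)$-skeleton *nodes*. Away from $\partial W$, each fiber of $p$ is a compact graph with boundedly many nodes, of bounded valence, and it is a 1-manifold elsewhere. Orient its edges so that a map $(p',h,\tau)$ preserves orientation exactly where $h$ increases. These orientations agree at points that are not nodes.

By Lemma 2.1.1, choose a fine bounded triangulation $Z$ of a cube in $\mathbb R^n$ in which the images of the simplices of dimension less than $n$ are subcomplexes. The images of all simplices are then subcomplexes. Triangulate the cells $\sigma\cap p^{-1}(z)$, $z\in Z$, without new vertices. This is a bounded subdivision of $W$ on which $p$ is simplicial.

Each top simplex now has exactly one *vertical* edge, that is, one edge collapsed by $p$. So we need only choose $h$ on the vertices, with different values at the ends of each vertical edge. Call an edge *descending* if $h$ decreases along it.

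*Step 2. The function $h$.* Let $\Gamma$ be a component of the fiber over a vertex of $Z$. Delete one edge from each arc between nodes, or one edge if $\Gamma$ is a circle without nodes. A forest remains. Hence there is an injective function $w$ on the vertices of $\Gamma$ that increases along all but boundedly many edges.

Choose algebraically independent numbers $\eta(\Gamma)$ and a small $\varepsilon>0$. On the vertices of $\Gamma$ put
$$h=\eta(\Gamma)+\varepsilon w,$$
except that we put $h=h_0$ where $\tau\le-\frac12$ and $h=h_1$ where $\tau\ge\frac32$. Extend linearly, and set $F=(p',h,\tau)$. This map is nondegenerate and has the required form near the ends.

*Step 3. Counting preimages.* Let $y=\sum_{i=0}^k\lambda_iy_i$ be an interior point of a simplex of $Z$ with vertices $y_i$. A component $\Gamma$ of $p^{-1}(y)$ converges, as $y$ tends to $y_i$, into a component $\Gamma_i$ of $p^{-1}(y_i)$.

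First suppose that $h$ is given by the displayed formula over all the $y_i$. Each edge of $\Gamma$ is parallel to a vertical edge of some $\Gamma_i$ lying in the same simplex. Since the triangulation is bounded, $\Gamma$ has boundedly many descending edges. It also has boundedly many nodes. So it is a union of boundedly many arcs on which $h$ is monotone, and $h$ takes each value boundedly often on $\Gamma$.

Next, only boundedly many components $\Gamma$ have the same $\Gamma_i$. To see this, take $y$ close to $y_i$. If $\Gamma_i$ has no nodes, then $p$ is a fibration near it and there is one such component. Otherwise every such component passes close to a node of $\Gamma_i$, and near those nodes the fiber has boundedly many edges.

Suppose that $h$ took the same value on very many components. We could then select $k+2$ of them whose components $\Gamma_i$ are pairwise distinct for each $i$. The corresponding vectors
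$$(\eta(\Gamma_0),\dots,\eta(\Gamma_k))\in\mathbb R^{k+1}$$
are affinely independent. Hence the $k+2$ numbers $\sum\lambda_i\eta(\Gamma_i)$ are never all equal. By compactness, their spread has a positive lower bound as $\lambda$ ranges over the closed simplex. But on $\Gamma$ the function $h$ differs from $\sum\lambda_i\eta(\Gamma_i)$ by $O(\varepsilon)$. There are finitely many selections, so this is a contradiction for small $\varepsilon$.

The remaining fibers lie in the collars, since $Z$ is fine. The collars contain boundedly many of the original simplices on which $F_i\times\tau$ reverses orientation. Each component of a fiber there contains a node or passes through one of these simplices, so the fiber has boundedly many components. Each of those simplices contains at most one vertical edge over a given vertex of $Z$. Thus the whole fiber has boundedly many descending edges, whichever formula defines $h$ over the $y_i$. The count follows as before.

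For the last assertion of the proposition, use the same proof with a bounded triangulation of the closed manifold and a generic map $p$ to $\mathbb R^{n-1}$, without collars. ∎

### 4.2. The second answer

**Theorem 4.2.1.** *For every $n\ge4$ and every $C$ there are an integer $d$ and a finite set of local moves with the following property. Two presentations whose degree and complexity are at most $C$ have homeomorphic total spaces if and only if their stabilizations to degree $d$ are related by isotopy and these moves.*

*Proof.* Take the map $F$ of Proposition 4.1.1 and extend it as a product to $M\times\mathbb R$.

In the product region at the lower end, the reversed part consists of at most $C$ prisms. In each of them choose one cell whose image is a half-infinite prism topped by a pyramid. Do the same at the upper end, and give each of these cells its own color.

Apply Lemma 2.1.1 to the images of the simplices and of these cells, truncated in the product ends. Pulling back gives a bounded triangulation on which $F$ is simplicial, with a bounded triangulation of the target. Let each remaining reversed simplex be a cell.

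The image of such a cell meets boundedly many simplices of the target, and each of those has boundedly many preimages. So a greedy coloring uses boundedly many colors. The folded path is bounded, because the fibers of $F$ and the triangulation are.

We may add unused colors so that their number $r$ depends only on $n$ and $C$. Now apply Proposition 3.2.2, with $d=r+1$. ∎

**Theorem 4.2.2.** *For every $n\ge4$ there is a constant $C(n)$ such that every closed connected oriented $n$-manifold has a presentation with degree and complexity at most $C(n)$.*

*Proof.* Take the map to $\mathbb R^n$ from Proposition 4.1.1. Make it simplicial and color its reversed simplices as in the previous proof. The associated covering $X\to S^n$ has bounded degree, and its branch set lies in a bounded linear complex.

Choose a good admissible graph in $X$ with vertices of valence at most three and with generic piecewise linear image. Choose a thin strip along it, made of boundedly many convex pieces near each point. Adding a sheet along this strip gives a presentation of the manifold, by §3.1.

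By Lemma 2.1.1 its branch set is a subcomplex of a bounded triangulation of a cube. Doubling the cube gives a bounded triangulation of $S^n$. ∎

Together, the last two theorems describe closed connected oriented PL $n$-manifolds by coverings of one fixed degree, built from finitely many local models, modulo isotopy and finitely many local moves.

## 5. Some open questions

1. Can one write down a short list of moves? Our list depends on choices of smoothings, whereas in dimension three two explicit moves suffice.
2. How small can the degree in Theorem 4.2.1 be? The case $n=3$ suggests $n+1$, provided the given degrees are no larger.
3. If the two given coverings are simple, can all intermediate coverings be taken simple?
4. Is there a version in which presentations carry smoothing data and the moves preserve the diffeomorphism type?

## Appendix A. Smoothings

A *smoothing* of a PL manifold $U$ without boundary is a smooth structure for which some triangulation of $U$ is smooth. A *concordance* is a smoothing of $U\times[0,1]$. It is *relative to* a closed set $A$ if it is a product near $A\times[0,1]$. The following facts hold in all dimensions. For (A1)–(A3) see [HM].

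**(A1)** Smoothings that are concordant relative to $A$ are diffeomorphic by a map that is the identity near $A$.

**(A2)** A concordance defined near a closed set, and starting from a given smoothing of $U$, agrees on a smaller neighborhood with a concordance of all of $U$ starting from that smoothing.

**(A3)** Given a smoothing near the boundary of an $i$-simplex, the concordance classes of its extensions near the simplex, relative to the boundary, form a set that is empty or in bijection with $\pi_i(PL/O)$. These groups are finite: they vanish for $i\le6$ (the case $i=4$ is [C]), and for larger $i$ they are the groups of homotopy spheres [KM].

**(A4)** Let a finite complex be embedded in $\mathbb R^n$ by a map that is smooth and of maximal rank on each simplex. On a sufficiently fine subdivision whose simplices have thickness bounded below, the *secant map*, which is linear on simplices and has the same values at the vertices, is again an embedding ([Mu], §§8–9).
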